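# The approximation threshold of metric k-means is 1 + 8/e, with or without social fairness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(1+8/e+\varepsilon)$-approximation for metric $k$-means. This is optimal unless P = NP, and the best previous ratio was $4.9+\varepsilon$. The same ratio holds for socially fair $k$-means with any fixed number $m$ of groups, where the best previous constant independent of $m$ was about 98. For arbitrary $m$, the ratio is attained against the standard LP in polynomial time with $O(m/\varepsilon^4)$ extra centers. We also give a constant-factor approximation in time $f(m)\,\mathrm{poly}(n)$, answering a question of Ghadiri, Singh and Vempala.

## 1. Introduction

We are given clients and a set $F$ of candidate facilities in an $n$-point metric $d$, an integer $k$, and nonnegative client weights $\pi_g(j)$ for groups $g\in[m]$. *Socially fair $(\ell_p,k)$-clustering* asks for $S\subseteq F$ with $|S|\le k$ minimizing
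$$\mathrm{cost}(S)=\max_g\sum_j\pi_g(j)\,d(j,S)^p .$$
The cases $p=1$ and $p=2$ are socially fair $k$-median and $k$-means. For $m=1$ they are ordinary metric $k$-median and $k$-means.

The standard LP minimizes $\max_g\sum_{i,j}\pi_g(j)d(i,j)^px_{ij}$ subject to $\sum_ix_{ij}=1$, $0\le x_{ij}\le y_i\le1$ and $\sum_iy_i\le k$. Throughout,
$$\alpha=1+8/e\approx3.943 .$$

### Previous results

**Metric $k$-means.** Approximation within $\alpha-\varepsilon$ is NP-hard [JMS02, Fei98]. The upper bound has fallen from $9+\varepsilon$ [ANSW20] to $5.83$ [CCG+25], $5+\varepsilon$ [BGH+26] and $4.9+\varepsilon$ [ACC+26]. For $k$-median, a recent preprint [OAI26] reaches the corresponding threshold $1+2/e$.

**Socially fair clustering.** For unbounded $m$, the ratio $2^{O(p)}\log m/\log\log m$ is achievable [MV21], and its dependence on $m$ is optimal under a standard assumption [BCMN14]. The ratio $(3+\varepsilon)^p$ is achievable in time exponential in $k$ [GJ21]. Ghadiri, Singh and Vempala [GSV22] obtained:

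- ratio $(5+2\sqrt6)^p$ with $k+m$ centers;
- ratio $(5+2\sqrt6+\varepsilon)^p$ with $k$ centers in time $n^{O_{p,\varepsilon}(m^2)}$, which is about 98 for $k$-means.

They left open whether a constant ratio is possible in time $f(m)\,\mathrm{poly}(n)$.

### New results

**Theorem 1.** Socially fair $k$-means has a deterministic $(1+8/e+\varepsilon)$-approximation running in time $n^{O(m^2/\varepsilon^7)}$. Hence, if P ≠ NP, the approximation threshold of metric $k$-means is exactly $1+8/e$. The same holds for its socially fair version for every fixed $m$.

**Theorem 2.** For socially fair $k$-means, one can find in deterministic time $\mathrm{poly}(n,m,1/\varepsilon)$ a set of $k+O(m/\varepsilon^4)$ centers whose cost is at most $1+8/e+\varepsilon$ times the LP value.

**Theorem 3.**

(a) Socially fair $k$-median has a $(2+\varepsilon)$-approximation running in time $n^{O(m^2/\varepsilon^7)}$.

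(b) For every $p\ge1$, socially fair $(\ell_p,k)$-clustering has a randomized $2^{O(p)}$-approximation running in time $2^{O(m\log m)}\mathrm{poly}(n)$.

Running times omit a factor polynomial in the bit length of the input. We do not claim that the ratios in Theorem 3 are optimal.

### Method and credit

We use the iterative framework of Byrka et al. [BGH+26], in which opening a facility erases nearby fractional mass. From [OAI26] we take two ideas used there for $k$-median: erasure should taper with distance, and a client's potential should depend on time as well as on surviving mass.

There are two main new ingredients.

1. A quadratic taper suited to squared distances, with a sharp mean–variance inequality for it (Section 4).
2. A deterministic rule that controls the number of centers and all $m$ group costs at once (Section 5). It uses a barrier in the spirit of [BSS12] and needs no discretization of the LP solution.

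We assume $\varepsilon\le1/10$ and prove the ratios with $O(\varepsilon)$ in place of $\varepsilon$. Distinct facilities may be assumed to be at positive distance.

## 2. Two tools

The first tool adapts the iterative rounding of [KLS18, GSV22]. It loses a constant factor on connection costs and nothing on penalties.

**Lemma 4.** Let $0\le x_{ij}\le y_i$, $z_j=\sum_ix_{ij}\le1$, $D_j=\sum_ix_{ij}d(i,j)^p$ and $B_j\ge0$. In polynomial time one can find $S\subseteq F$ with $|S|\le\|y\|_1+m+1$, nonempty if $y\ne0$, such that for every $g$
$$\sum_j\pi_g(j)\min\{B_j,d(j,S)^p\}\le\sum_j\pi_g(j)\big[(1-z_j)B_j+10^pD_j\big].$$

*Proof.* Split facilities into co-located copies so that $x_{ij}\in\{0,y_i\}$. Fix a client $j$. Round its distances to the copies it uses up to powers of two, leaving zero as zero, and let $R_1<\dots<R_L$ be the resulting values.

*Demand* $(j,l)$ has radius $R_l$. Its set $S_{jl}$ consists of the copies used by $j$ at rounded distance at most $R_l$. The demand is *served* if $d(j,S)\le5R_l$. Put $c_{jl}=\min\{B_j,(5R_l)^p\}$ and $c_{j,L+1}=B_j$. Then
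$$\min\{B_j,d(j,S)^p\}\le c_{j1}+\sum_l(c_{j,l+1}-c_{jl})\,\mathbf 1[(j,l)\text{ is unserved}].$$
If each indicator is replaced by $1-y(S_{jl})$, the right side is at most $(1-z_j)B_j+10^pD_j$.

Initially all demands are *active*. Let
$$\Lambda_g=\sum_{(j,l)\text{ active}}\pi_g(j)(c_{j,l+1}-c_{jl})(1-y(S_{jl})).$$
We maintain a family $\mathcal K$ of inactive demands, initially empty, whose sets are disjoint and have mass one. Repeat the following steps while one applies.

- If an active demand has mass one, deactivate it. If its set meets that of a member of $\mathcal K$ of no larger radius, let it point to that member. Otherwise add it to $\mathcal K$, remove the members whose sets it meets, and let them point to it.
- Otherwise, suppose $|\mathrm{supp}\,y|>|\mathcal K|+m+1$. Choose a nonzero direction on the support that preserves $\|y\|_1$, every $\Lambda_g$, and the masses of the members of $\mathcal K$. Move until a coordinate vanishes or an active demand reaches mass one.

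This ends after polynomially many steps, and no $\Lambda_g$ ever changes. Output $S=\mathrm{supp}\,y$. The size bound follows from $|\mathcal K|\le\|y\|_1$.

Follow the pointers from an inactive demand of radius $R$. The first step does not increase the radius, and each later step at least halves it. The chain ends in $\mathcal K$, so $S$ has a point within $R+2R+2(R/2)+\dots\le5R$ of the client. Thus every inactive demand is served.

An unserved active demand has mass zero, and every active demand has mass at most one. So the unserved demands have total weight at most $\Lambda_g$ in group $g$. ∎

**Fact 5.** Suppose we must choose $r$ vectors in $\mathbb R^m_{\ge0}$, either one from each of $r$ lists or $r$ from a single list, to minimize the maximum coordinate of their sum. For $0<\varepsilon\le 1$, a $(1+\varepsilon)$-approximation can be found in $(2r/\varepsilon)^{O(m)}$ times polynomial time.

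To see this, guess the largest entry $A$ in an optimal choice and discard vectors with a larger entry. Round all entries up to multiples of $\varepsilon A/r$, and use dynamic programming over the partial sums.

## 3. Moves and the client potential

In Sections 3–6, $p=2$.

A *state* consists of a time $\tau\ge0$, a nonempty set $O$ of open facilities, and numbers $0\le x_{ij}\le y_i\le1$ with $\sum_ix_{ij}\le1$. For a fixed client $j$ we drop the index $j$ and write
$$c_i=d(i,j)^2,\qquad z=\sum_ix_i,\qquad D=\sum_ix_ic_i,\qquad B=d(j,O)^2 .$$

### The potential

With $w=e^{-\tau}$, put
$$b=8\int_0^1se^{-sw}\,ds=\frac{8(1-e^{-w}-we^{-w})}{w^2},\qquad a=9-8e^{-w}-2bw,\qquad\theta=\frac b6 .$$
Primes denote derivatives in $w$, and dots derivatives in $\tau$. We have $wb'=8e^{-w}-2b$ and $a'=-wb'$. As $w$ goes from 0 to 1, $b$ decreases from $4$ to $8-16/e$, and $a$ increases from $1$ to $24/e-7$. Hence
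$$1\le a<2,\qquad \tfrac13<\theta\le\tfrac23,\qquad a+b=\alpha\ \text{ at }\tau=0 .$$
Since $\dot b=2b-8e^{-w}$ and $\dot a=8we^{-w}-2bw$, comparing coefficients of $z$ gives
$$1+9z+b(z-w)^2-z(a+bz)-(a+2bz)+\dot a+\dot bz=0.\tag{1}$$

Let $\hat a=a+\varepsilon e^\tau$. We only use times $\tau\le\tau_*:=\ln(100/\varepsilon)$. The client's potential is
$$G=(1-z)B+(\hat a+bz)D .$$

### The taper

For a facility $v$ and a radius $\lambda>0$, let $r_{iv}$ be the number
$$\frac{d(i,v)-(1-\theta)\lambda}{\theta\lambda}$$
clipped to $[0,1]$, and let $K_{iv}=1-r_{iv}^2$. The sum $\sum_iy_iK_{iv}$ is continuous and nondecreasing in $\lambda$, and equals $y_v$ for small $\lambda$.

For $v\notin O$, use the largest radius $\lambda_v\le d(v,O)$ at which this sum is at most one. For $v\in O$, put $\lambda_v=0$, $r_{iv}=1$ and $K_{iv}=0$. Let $\nu_v=1-\sum_iy_iK_{iv}\ge0$. Then
$$\begin{aligned}r_{iv}>0&\ \Rightarrow\ (1-\theta+\theta r_{iv})\lambda_v\le d(i,v),\\ r_{iv}<1&\ \Rightarrow\ (1-\theta+\theta r_{iv})\lambda_v\ge d(i,v),\\ \nu_v>0&\ \Rightarrow\ \lambda_v=d(v,O).\end{aligned}\tag{2}$$

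### The moves

- **Open$(i,f)$**, for $0<f\le1$. Add $i$ to $O$ and multiply each $y_v$ by $1-fK_{iv}$. Each client either multiplies each $x_v$ by $1-fK_{iv}$, or multiplies all of $x$ by $1-f$. It takes the option giving smaller $G$.
- **Wait$(h)$**, for $0<h\le1$. Multiply each $y_v$ and $x_{vj}$ by $1-h\nu_v$, and add $h$ to $\tau$.

Both moves produce a state. Define $\hat e_v=(\hat a+bz)c_v+bD$ and
$$\begin{aligned}\mathrm{out}_i&=\sum_vx_vK_{iv}\Big(\min\{B,c_i\}-\hat e_v+\tfrac b2K_{iv}(zc_v+D)\Big),\\ \mathrm{in}_i&=c_i-G,\\ \mathrm{wait}&=\sum_vx_v\nu_v(B-\hat e_v)+(\dot{\hat a}+\dot bz)D .\end{aligned}$$
Below, $C\ge1$ is a sufficiently large absolute constant.

**Lemma 6.** Open$(i,f)$ changes $G$ by at most $f\min\{\mathrm{out}_i,\mathrm{in}_i\}$. Wait$(h)$ changes $G$ by at most $h\cdot\mathrm{wait}+Ch^2G$.

*Proof.* Put $z_K=\sum_vx_vK_{iv}$ and $D_K=\sum_vx_vK_{iv}c_v$. The first option changes $G$ by at most
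$$fz_K\min\{B,c_i\}-f(\hat a+bz)D_K-fbz_KD+f^2bz_KD_K .$$
By the AM–GM inequality,
$$z_KD_K=\sum_{v,v'}x_vx_{v'}K_{iv}K_{iv'}\frac{c_v+c_{v'}}2\le\sum_vx_vK_{iv}^2\,\frac{zc_v+D}2 .$$
This gives the bound $f\cdot\mathrm{out}_i$.

Under the second option the missing mass becomes $(1-f)(1-z)+f$. So the new potential is at most $(1-f)G+fc_i$.

Under Wait$(h)$, the term $(1-z)B$ is affine in $h$. The other term has second derivative $O(D)$ in $h$, and $D\le G$. ∎

The next lemma is the core of the paper. It is proved in Section 4.

**Lemma 7 (main inequality).** For all $w,z\in(0,1]$ there are $J_2,J_0\ge0$ with $J_2+J_0=b(z-w)^2/z$ and the following property.

Let $t,\lambda\ge0$. Let $(X,r)$ be a finitely supported random pair in $\mathbb R_{\ge0}\times[0,1]$ such that $(1-\theta+\theta r)\lambda\le t+X$ whenever $r>0$. Put
$$\mu=\mathbb EX,\quad M=\mathbb EX^2,\quad V=M-\mu^2,\quad\kappa=1-\mathbb Er^2,\quad q=\tfrac b2(t^2+M).$$
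Then for every $\bar r\in[0,1]$,
$$(1-\kappa)\Big[\big(t+(1-\theta+\theta\bar r)\lambda\big)^2+(1-\bar r^2)q\Big]+\kappa\big[at^2+(1+z)q\big]\le Q+J_2t^2+J_0M,\tag{3}$$
where
$$Q=(2t+\mu)^2+1.55\,(t-\mu)^2+3.45\,V .$$

If $t$ has the same distribution as $X$, then $\mathbb EQ=4M+5\mu^2+5V=9M$. This is how the lemma is used.

**Lemma 8 (drift).** For every state and client,
$$\mathrm{wait}+\sum_i\big[(y_i-x_i)\,\mathrm{out}_i+x_i\,\mathrm{in}_i\big]\le0,\tag{4}$$
$$|\mathrm{wait}|+\sum_i\big[(y_i-x_i)\,|\mathrm{out}_i|+x_i\,|\mathrm{in}_i|\big]\le CG.\tag{5}$$

*Proof.* Both are trivial if $z=0$. Otherwise draw a facility $i$ with probability $x_i/z$ and let $X=d(i,j)$, so that $M=D/z$. For each $v$ put
$$t_v=d(v,j),\qquad \kappa_v=\mathbb E\,K_{iv},\qquad q_v=\tfrac b2(t_v^2+M).$$
For fixed $v$, the weights $(y_i-x_i)K_{iv}$ and $\nu_v$ are nonnegative and sum to $1-z\kappa_v$.

The summand $\varepsilon e^\tau$ of $\hat a$ contributes
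$$\varepsilon e^\tau\Big[D-zD-\sum_vx_vc_v(1-z\kappa_v)\Big]\le0$$
to (4). So we may replace $\hat a$ by $a$, and $\hat e_v$ by $e_v=at_v^2+2zq_v$.

Write $Y_v(r)=(t_v+(1-\theta+\theta r)\lambda_v)^2$. By (2) and the triangle inequality, $c_i\le Y_v(r_{iv})$ if $K_{iv}>0$, and $B\le Y_v(1)$ if $\nu_v>0$. Hence, for some $\bar r\in[0,1]$, the terms indexed by $v$ in (4) total at most $x_v$ times
$$(1-z\kappa_v)\big[\min\{B,Y_v(\bar r)\}-e_v+z(1-\bar r^2)q_v\big].\tag{6}$$
Now use
$$(1-z\kappa_v)\min\{B,Y\}\le(1-z)B+z(1-\kappa_v)Y,$$
$$(1-z\kappa_v)(1-\bar r^2)\le(1-\kappa_v)(1-\bar r^2)+\kappa_v(1-z).$$
These show that (6) is at most $(1-z)B-e_v+zR_v$, where $R_v$ is the left side of (3) for $t=t_v$, $\lambda=\lambda_v$ and $r=r_{iv}$.

The hypothesis of Lemma 7 holds by (2), since $d(i,v)\le t_v+X$. Averaging (3) over $v$ gives
$$\sum_vx_v\,zR_v\le z^2(9+J_2+J_0)M=\big(9z+b(z-w)^2\big)D .$$
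Also,
$$\sum_vx_ve_v=(a+2bz)D,\qquad \sum_ix_i\,\mathrm{in}_i=D-z(1-z)B-z(a+bz)D .$$
The terms containing $B$ cancel. What remains is $D$ times the left side of (1). This proves (4).

For (5), expand the left side of (4). The terms $x_v\nu_vB$ and $(y_i-x_i)x_vK_{iv}\min\{B,c_i\}$ are nonnegative. All other terms have total absolute value $O(G)$, because the weights for each $v$ sum to at most one. By (4), the nonnegative terms also total $O(G)$. ∎

## 4. Proof of the main inequality

All decimals in this section are exact. A concavity argument will reduce (3) to two extreme cases.

### Step 1: bounds on the coefficients

Let $J=b(z-w)^2/z$ and $E=b(1+z)-J$. We claim
$$a+E-\tfrac13J\le9-6\theta,\qquad a+\tfrac12E\le4,\qquad a+E\le6.37,\qquad\tfrac12(E-J)\le2.35.\tag{7}$$

*First bound.* By AM–GM, $z-\frac43(z-w)^2/z\le\frac43w$. So it suffices to show $b(2-\frac23w)\le8e^{-w}$, that is,
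$$\frac{e^w-1-w}{w^2}\le\frac1{2(1-w/3)} .$$
This holds term by term in the power series, since $(l+2)!\ge2\cdot3^l$.

*Second bound.* Since $z\le1$, we have $E\le b(1+2w-w^2)$. The function $a+\frac b2(1+2w-w^2)$ has derivative $(1-w)\big(b+\frac{1+w}2b'\big)$. This is nonnegative because $|b'|\le b$. So the function is at most its value $\alpha$ at $w=1$.

*Last two bounds.* The alternating series give, on $[0,1]$,
$$b\le\bar b:=4-\tfrac83w+w^2-\tfrac15w^3,\qquad e^{-w}\ge1-w+\tfrac12w^2-\tfrac16w^3+\tfrac1{30}w^4 .$$
Therefore
$$a+E\le9-8e^{-w}+b(1-w^2)\le P_1:=5+\tfrac{16}3w-7w^2+\tfrac{19}5w^3-\tfrac{19}{15}w^4+\tfrac15w^5 .$$
Using $z/2+w^2/z\ge\sqrt2\,w$, we also get
$$\tfrac12(E-J)=b\Big(\tfrac12+2w-\tfrac z2-\tfrac{w^2}z\Big)\le P_2:=\bar b\,(0.5+0.59w).$$
Both $P_1''$ and $P_2''$ increase on $[0,1]$, and their values at 1 give $P_1''\le-2.4$ and $P_2''\le-0.6$. Moreover,
$$P_1(0.6)<6.353,\quad|P_1'(0.6)|<0.08,\qquad P_2(0.75)<2.336,\quad|P_2'(0.75)|<0.05 .$$
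Thus $P_1<6.353+0.08^2/4.8<6.37$ and $P_2<2.336+0.05^2/1.2<2.35$. This proves (7).

Now set
$$\delta=\max\{0,\tfrac12E-2.35\},\qquad J_2=\tfrac12J-\delta,\qquad J_0=\tfrac12J+\delta .$$
The last bound in (7) gives $J_2\ge0$. Write
$$\hat J=J_2t^2+J_0M,\qquad W=at^2+(1+z)q .$$
Then $W-\hat J=(a+\frac12E+\delta)t^2+(\frac12E-\delta)M$. Use the second bound in (7) when $\delta=0$, and the third when $\delta>0$. This gives
$$W-\hat J\le\overline W:=4.02\,t^2+2.35\,M\quad\text{coefficientwise.}\tag{8}$$
If $\delta>0$, then $a+2\delta\le1.67$. Since $1\le a<2$, in all cases
$$1\le a+\tfrac83\delta\le2.\tag{9}$$

### Step 2: reformulation

Put $N=\sqrt{1-\kappa}$, $\eta=\theta(1-\bar r)$ and $\gamma=1-\eta$. Since $b=6\theta$ and $\theta\le\frac23$,
$$(1-\bar r^2)q=3(2\eta-\eta^2/\theta)(t^2+M)\le q_\eta:=(6\eta-4.5\eta^2)(t^2+M).$$
It therefore suffices to prove that
$$\Theta:=Q+\hat J-N^2\big[(t+\gamma\lambda)^2+q_\eta\big]-\kappa W\ \ge\ 0 .$$

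Fix $t,\lambda,N,\eta$, and regard $\Theta$ as a function of real variables $(\mu,M)$, with $V=M-\mu^2$. Because
$$Q=5.55t^2+0.9t\mu-0.9\mu^2+3.45M,$$
the function $\Theta$ is **concave** in $(\mu,M)$. It is also **increasing** in $M$: by (8), the coefficient of $M$ is at least $3.45-2N^2-2.35\kappa>0$.

Let $T=\mu-t$, $u=\lambda-t-\mu$ and $A=t+\gamma(t+\mu)$. We claim that for $V\ge0$,
$$\Gamma:=Q-A^2-q_\eta\ \ge\ \gamma^2\big(1.25\,T^2+3.45\,V\big).\tag{10}$$
Expanding gives
$$\Gamma=(1.55-2\eta+3.5\eta^2)T^2-(2+5\eta)\,T\eta\mu+5(\eta\mu)^2+(3.45-6\eta+4.5\eta^2)V .$$
The coefficient of $V$ is at least $3.45\gamma^2$. Completing the square in $\eta\mu$ bounds the remaining terms below by $(1.35-3\eta+2.25\eta^2)T^2$. This coefficient exceeds $1.25\gamma^2$ by $0.1-0.5\eta+\eta^2>0$, which proves (10).

### Step 3: the first extreme case

**Claim A.** *If $\mu\ge-t$, $V\ge0$ and $Nu\le\sqrt{\kappa V}$, then $\Theta\ge0$.*

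We have $0\le N(t+\gamma\lambda)\le NA+\gamma\sqrt{\kappa V}$ and $\kappa W-\hat J\le\kappa\overline W$. Writing $Q=(N^2+\kappa)Q$, we get
$$\Theta\ge\Gamma N^2-2\gamma A\sqrt V\cdot N\sqrt\kappa+(Q-\overline W-V)\kappa .$$
Here $Q-\overline W-V=H+0.1V$, where $H=1.53t^2+0.9t\mu+0.2\mu^2\ge0$. Also $0\le A\le2t+\mu$. By (10), the quadratic form in $(N,\sqrt\kappa)$ is nonnegative provided that
$$(1.25T^2+3.45V)(H+0.1V)-(2t+\mu)^2V\ge0 .$$
The left side equals
$$0.345V^2-T(0.31\mu+1.205t)V+1.25T^2H+(0.0735t^2+0.125T^2)V .$$
If $-t\le\mu\le t$, every term is nonnegative. If $\mu>t$, comparing coefficients gives $(0.31\mu+1.205t)^2\le H\le4(0.345)(1.25)H$. So the first three terms have a nonnegative sum. This proves Claim A.

### Step 4: the second extreme case

**Claim B.** *If $\mu\ge0$, $V=0$ and $u\le\theta\lambda(1-N)$, then $\Theta\ge0$.*

By homogeneity, and continuity at $\mu=0$, assume $\mu=M=1$. Put
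$$x=1-N,\qquad\varphi=\frac N{1-\theta x},\qquad P=\varphi^2-N^2,\qquad L=(t+1)(2t+1).$$
The hypothesis gives $N\lambda\le\varphi(t+1)$. Next,
$$0\le P=\frac{N^2\theta x(2-\theta x)}{(1-\theta x)^2}\le2\theta Nx\le\theta\kappa,\tag{11}$$
because
$$2(1-\theta x)^2-N(2-\theta x)=x(2-3\theta)+\theta x^2(2\theta-1)\ge2x^2(1-\theta)^2 .$$

Since $2N(\varphi-N)\le P$,
$$N^2(t+\gamma\lambda)^2\le N^2A^2+P(t+1)\big(\gamma^2(t+1)+\gamma t\big)\le N^2A^2+\gamma^2PL+(1-\gamma^2)Pt(t+1).$$
Let $R=\kappa(Q-W)+\hat J$. By (8) and (11),
$$R\ge\kappa(1.53t^2+0.9t+0.2)\ge Pt(t+1).$$
Together with (10), these give $\Theta\ge\gamma^2(1.25N^2T^2+R-PL)$. It remains to prove
$$\Omega(N^2):=1.25N^2T^2+(1-N^2)(Q-W)+\hat J\ \ge\ PL.\tag{12}$$

**The range $N\ge\frac12$.** Here we prove the stronger bound $\Omega\ge2\theta NxL$. Since $\kappa\le\frac34$ and $\hat J\ge0$,
$$\Omega\ge1.25N^2T^2+\kappa Y,\qquad Y:=Q-W+\tfrac43\hat J=Y_2t^2+0.9t+Y_0 .$$
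The first bound in (7) gives $Y_2+Y_0\ge6\theta-0.9$. By (9), $Y_2-Y_0=3-a-\frac83\delta\in[1,2]$. By (8), $Y_0\ge0.2$. Consequently
$$Y_2\ge3\theta,\qquad Y_0\ge Y_*:=\max\{0.2,\ 3\theta-1.45\}.$$

Suppose $t\ge1$. The function $Y-\theta L$ is nonnegative at $t=1$. Its derivative $2(Y_2-2\theta)t+0.9-3\theta$ is positive for $t\ge1$. So $\Omega\ge\kappa\theta L\ge2\theta NxL$.

Suppose $t\le1$. Then $Y\ge\tilde Y:=(6\theta-0.9-Y_*)t^2+0.9t+Y_*$, and
$$\theta L-\tilde Y=T(\beta_0+\beta_1t),\qquad\beta_0=\theta-Y_*\in[0,0.35],\quad\beta_1=4\theta-0.9-Y_*\in[0,1.25].$$
Comparing coefficients gives $(\beta_0+\beta_1t)^2\le1.25\tilde Y$. By AM–GM,
$$2Nx(\theta L-\tilde Y)\le1.25N^2T^2+x^2\tilde Y .$$
Since $\kappa=2Nx+x^2$, we again get $\Omega\ge2\theta NxL$.

**The range $N\le\frac12$.** The function $\Omega$ is affine. We have just shown $\Omega(\frac14)\ge\frac12\theta L$, and (8) gives $\Omega(0)\ge1.53t^2+0.9t+0.2\ge0.2L$. Thus
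$$\Omega(N^2)\ge\big(0.2(1-4N^2)+2\theta N^2\big)L .$$
So it suffices to show $\varphi^2\le0.2+(0.2+2\theta)N^2$. As $\varphi^2$ is convex in $\theta$, we only need to check $\theta=0$ and $\theta=\frac23$.

For $\theta=0$ the inequality says $N^2\le\frac14$. For $\theta=\frac23$ we have $\varphi=3N/(1+2N)$, and Hölder's inequality gives
$$(1+2N)^2\Big(\tfrac{23}{15}N^2+\tfrac15\Big)\ge N^2\Big(\big(\tfrac{23}{15}\big)^{1/3}+\big(\tfrac45\big)^{1/3}\Big)^3\ge(1.153+0.928)^3N^2\ge9N^2 .$$
This proves (12), and hence Claim B.

### Step 5: interpolation

Return to the random pair $(X,r)$, and let $s=\theta\lambda$. If $r>0$, the hypothesis says $sr\le X+t-\lambda+s$. Hence $\xi r\le X+t-\lambda+\xi$ for every $\xi\ge s$. The squared inequality also holds when $r=0$. Taking expectations,
$$\xi^2N^2\le V+(\xi-u)^2\qquad\text{for all }\xi\ge s.\tag{13}$$
There are three cases.

1. **$u\le s(1-N)$.** Monotonicity in $M$ and Claim B give $\Theta(\mu,M)\ge\Theta(\mu,\mu^2)\ge0$.

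2. **$u\ge s\kappa$ and $u>0$.** Letting $\xi\to\infty$ in (13) shows $\kappa>0$. Taking $\xi=u/\kappa$ gives $N^2u^2\le\kappa V$, so Claim A applies.

3. **$s(1-N)<u<s\kappa$.** Taking $\xi=s$ gives
$$M\ge M_0(\mu):=\mu^2+s^2N^2-(s-\lambda+t+\mu)^2 .$$
The function $M_0$ is affine, so $\Theta(\mu,M_0(\mu))$ is concave in $\mu$. It suffices to check the two endpoints of the interval.
   - At $u=s(1-N)$ we have $V=0$, and $\mu$ has increased. Claim B applies.
   - At $u=s\kappa$ we have $V=s^2N^2\kappa$, so $Nu=\sqrt{\kappa V}$. Also $t+\mu=\lambda-s\kappa\ge0$. Claim A applies.

This proves Lemma 7. ∎

## 5. The algorithm: proof of Theorem 2

Solve the LP. If its value is zero, apply Lemma 4 with $B_j=\max_id(i,j)^2$. Otherwise scale the weights so that the value is one.

Start from the LP solution at $\tau=0$, with one arbitrary facility open. Put $\rho=\varepsilon/\tau_*$ and define
$$\sigma_g=\alpha+2\varepsilon+\rho\tau-\sum_j\pi_g(j)G_j,\qquad\Psi=\#\{\text{openings so far}\}+\|y\|_1+\sum_g\frac1{\sigma_g}.$$
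Initially $G_j=(\alpha+\varepsilon)D_j$, so $\sigma_g\ge\varepsilon$ and $\Psi\le k+1+m/\varepsilon$. Set
$$C_1=11C,\qquad\zeta=\frac\rho{6C_1},\qquad\Lambda=\frac{C_1^2}{2\zeta^2\rho},\qquad\Psi_*=k+1+\frac m\varepsilon+m\Lambda\tau_* .$$
Then $\Psi_*=k+O(m\varepsilon^{-3}\log^4(1/\varepsilon))=k+O(m/\varepsilon^4)$. Let $h$ be the largest number at most $\zeta/(C_1\Psi_*)$ for which $\tau_*/h$ is an integer.

We maintain the invariant
$$\sigma_g>0\ \text{ for all }g,\qquad\Psi\le k+1+m/\varepsilon+m\Lambda\tau.\tag{14}$$
It implies $\sigma_g\ge1/\Psi_*$ and $\sum_j\pi_g(j)G_j\le5$.

### The effect of a move

For each $i$ with $y_i>0$, define
$$\Delta_{ig}=\sum_j\pi_g(j)\frac{(y_i-x_{ij})\,\mathrm{out}_{ij}+x_{ij}\,\mathrm{in}_{ij}}{y_i}.$$
Also define
$$\Delta_{0g}=\sum_j\pi_g(j)(\mathrm{wait}_j+ChG_j)-\rho .$$
By Lemma 6, Open$(i,f)$ lowers $\sigma_g$ by at most $f\Delta_{ig}$, and Wait$(h)$ lowers it by at most $h\Delta_{0g}$. By Lemma 8,
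$$\Delta_{0g}+\sum_iy_i\Delta_{ig}\le\zeta-\rho,\qquad|\Delta_{0g}|+\sum_iy_i|\Delta_{ig}|\le C_1.\tag{15}$$

Choose $f_i$ by
$$\frac1{f_i}=1+\sum_g\frac{|\Delta_{ig}|}{\zeta\sigma_g}.$$
Then $f_i|\Delta_{ig}|\le\zeta\sigma_g$ and $h|\Delta_{0g}|\le\zeta\sigma_g$. So Open$(i,f_i)$ and Wait$(h)$ keep every $\sigma_g$ positive.

For $|s|\le\zeta$ we have $(1-s)^{-1}\le1+s+2\zeta|s|$. Hence these moves change $\Psi$ by at most $f_i\psi_i$ and $h\psi_0$ respectively, where
$$\psi_i=\frac1{f_i}-\sum_vy_vK_{iv}+\sum_g\frac{\Delta_{ig}+2\zeta|\Delta_{ig}|}{\sigma_g^2},$$
$$\psi_0=-\sum_vy_v\nu_v+\sum_g\frac{\Delta_{0g}+2\zeta|\Delta_{0g}|}{\sigma_g^2}.$$
In $\psi_0+\sum_iy_i\psi_i$, the erased mass cancels the term $\sum_iy_i$, because $\nu_v+\sum_iy_iK_{iv}=1$. By (15),
$$\psi_0+\sum_iy_i\psi_i\le\sum_g\Big(\frac{C_1}{\zeta\sigma_g}-\frac\rho{2\sigma_g^2}\Big)\le m\Lambda.\tag{16}$$

### The rule

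> While $\tau<\tau_*$: if some $i$ with $y_i>0$ has $\psi_i\le0$, perform Open$(i,f_i)$. Otherwise perform Wait$(h)$.

An opening does not increase $\Psi$. When the algorithm waits, (16) gives $\psi_0\le m\Lambda$. So (14) is maintained. There are at most $\Psi_*$ openings and exactly $\tau_*/h$ waits, and both numbers are polynomial in $n$, $m$ and $1/\varepsilon$.

At time $\tau_*$ we have $G_j\ge(1-z_j)B_j+100D_j$. Apply Lemma 4 to the final state to obtain $S$, and output $O\cup S$. The cost of group $g$ is at most
$$\sum_j\pi_g(j)G_j<\alpha+3\varepsilon .$$
The number of centers is at most $|O|+\|y\|_1+m+1\le\Psi_*+m+1$.

We have described the algorithm with real arithmetic. The radii can be found by bisection, there are polynomially many moves, and the slacks $\sigma_g$ stay inverse-polynomially large. With polynomially many bits of precision, the accumulated error in $\Psi$ is therefore below one, which does not affect the result. ∎

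## 6. Removing the extra centers: proof of Theorem 1

This reduction follows ideas of [ABS10, LS16, GSV22]. Let $c=O(m/\varepsilon^4)$ be an integer bound on the surplus in Theorem 2. If $k\le c+1$, use exhaustive search.

Otherwise, let $O^*$ be an optimal solution with $k$ centers and cost OPT. Let $U$ be the output of Theorem 2, so $|U|\le k+c$ and $\mathrm{cost}(U)\le5\,\mathrm{OPT}$.

For $o\in O^*$, let $o^+$ be a nearest other center of $O^*$. Call $o$ *bad* if $d(o,U)>\varepsilon\,d(o,o^+)$. Put $H=\lceil144cm/\varepsilon^3\rceil$. We run the procedures for both cases below and return the best solution found.

**Case 1: at least $H$ centers are bad.** If client $j$ is served in $O^*$ by a bad center $o$, then
$$d(j,o^+)\le d(j,o)+\frac{d(o,U)}\varepsilon\le\frac2\varepsilon\big(d(j,o)+d(j,U)\big).$$
Let $R_o$ be the cost of serving the clients of $o$ from $o^+$, summed over all groups. Then
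$$\sum_{o\text{ bad}}R_o\le48m\,\mathrm{OPT}/\varepsilon^2 .$$

The graph with edges $\{o,o^+\}$ is 3-colorable, since no subgraph has more edges than vertices. Some color class contains at least $H/3$ bad centers. Among these, the $c$ with smallest $R_o$ have total at most $\varepsilon\,\mathrm{OPT}$.

Delete these $c$ centers. Their neighbors $o^+$ survive, so the remaining $k-c$ centers cost at most $(1+\varepsilon)\mathrm{OPT}$. Theorem 2 with budget $k-c$ therefore returns at most $k$ centers of cost $(\alpha+O(\varepsilon))\mathrm{OPT}$.

**Case 2: fewer than $H$ centers are bad.** Put $\tilde o=o$ for bad $o$, and let $\tilde o$ be a nearest point of $U$ otherwise. Since $d(o,\tilde o)\le\varepsilon\,d(o,o^+)$, the points $\tilde o$ are distinct.

Their set $Z$ has at most $H$ points outside $U$ and omits at most $c+H$ points of $U$. So we can enumerate $n^{O(H)}$ sets of size $k$, one of which is $Z$.

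Partition the clients by their nearest point of $Z$. Suppose $j$ is served by $o_1$ in $O^*$ but lies in the part of $\tilde o_2$, where $o_2\ne o_1$. Then
$$d(j,o_2)\le d(j,o_1)+2\varepsilon\,d(o_1,o_2)\le d(j,o_1)+2\varepsilon\big(d(j,o_1)+d(j,o_2)\big).$$
So serving the part of each $\tilde o$ from $o$ costs at most $\big(\frac{1+2\varepsilon}{1-2\varepsilon}\big)^2\mathrm{OPT}$. Fact 5 now finds one facility per part, with cost $(1+O(\varepsilon))\mathrm{OPT}$.

The total running time is $n^{O(H)}=n^{O(m^2/\varepsilon^7)}$.

**The matching lower bound** is the known one [JMS02]. It is NP-hard to distinguish set systems in which $k$ sets cover everything from those in which any $k$ sets cover at most a $1-1/e+\varepsilon$ fraction [Fei98]. Make the sets facilities and the elements clients. Use distance 1 for incident pairs, 3 for non-incident pairs, and 2 within each side. The average squared distance is then either 1 or at least $1+8/e-8\varepsilon$. ∎

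## 7. Proof of Theorem 3

**(a)** Use unsquared distances for $c_i$ and $B$, and the constants $\theta=\varepsilon$, $b=0$ and $a=2/(1-\varepsilon)$. Only the use of Lemma 7 and (1) in the proof of (4) needs to be replaced.

In that proof we may now take
$$R_v=\mathbb E\big[(1-K_{iv})(t_v+\lambda_v)+K_{iv}\,at_v\big].$$
If $K_{iv}<1$, then (2) gives $(1-\theta)\lambda_v\le t_v+X$. Hence $R_v\le\frac a2(2t_v+\mathbb EX)$, and $\sum_vx_vzR_v\le\frac32azD$. The left side of (4) is therefore at most
$$D\big(1-az-a+\tfrac32az\big)\le D(1-a/2)\le0 .$$
Sections 5 and 6 then apply with $a$ in place of $\alpha$ and with unsquared distances.

**(b)** Apply Lemma 4 to the LP optimum, with $B_j=\max_id(i,j)^p$. This gives $U$ with $|U|\le k+m+1$ and cost at most $10^p\,\mathrm{OPT}$. Assume $r=|U|-k>0$, since otherwise we are done.

As in [GJ21], let $U^*\subseteq U$ be a $k$-set containing a nearest point of $U$ to each center of an optimal solution $O^*$. Then $d(j,U^*)\le2d(j,O^*)+d(j,U)$ for every client $j$.

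We use random separation [CCC06]. Color each point of $U$ red or blue uniformly at random. With probability at least $4^{-r}$, every point of $U\setminus U^*$ is red and has a blue nearest point in $U^*$. Assume this happens.

Assign each client to its nearest point of $U$. For each red point $i$, let $v_i\in\mathbb R^m$ list the group costs of reassigning its clients to their nearest blue points. A client $j$ of $i\in U\setminus U^*$ then travels at most
$$d(j,i)+d(i,U^*)\le2d(j,U)+d(j,U^*)\le3d(j,U)+2d(j,O^*).$$
By Minkowski's inequality, $\big\|\sum_{i\in U\setminus U^*}v_i\big\|_\infty\le32^p\,\mathrm{OPT}$.

Fact 5 finds $r$ red points whose vectors sum to at most twice this bound in every coordinate. Deleting them leaves $k$ centers of cost at most $(10^p+2\cdot32^p)\mathrm{OPT}$. Repeating $O(4^r\log n)$ times succeeds with high probability, in total time $2^{O(m\log m)}\mathrm{poly}(n)$. ∎
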